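# Causal coding of stationary diffusions by white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider Wiener's coding problem in continuous time: when is a stationary process the image of a white noise under a map that commutes with time shifts and is non-anticipative in both directions? We give a necessary and sufficient condition in terms of co-adapted couplings. We then show that the coding property passes to every causal factor that has a Brownian innovation. Finally, we prove that positive recurrent elliptic diffusions are classified up to causal isomorphism by their dimension alone, and that the two-dimensional Navier–Stokes equation admits such a coding when enough modes are forced.

---

In his lectures *Nonlinear Problems in Random Theory* [23], Norbert Wiener proposed to analyse a stationary process $X$ by coding it in white noise. In continuous time (see Nisio [18] and McKean [17]), the problem is to find a Brownian motion $(W_t)_{t\in\mathbb R}$ and a measurable map $\Phi$ such that, for all $t$,

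$$X_t=\Phi(W_{t+s}-W_t,\ s\le 0),\qquad \sigma(X_s,\ s\le t)=\sigma(W_s-W_r,\ r\le s\le t).\tag{1}$$

Square-integrable functions of $X_t$ then have chaos expansions with time-invariant kernels, and nonlinear prediction reduces to truncating multiple Wiener integrals. For purely nondeterministic scalar Gaussian processes, (1) is the classical moving average representation. For a stationary solution of a stochastic differential equation, the driving noise can serve as $W$ when solutions driven by the same noise synchronize; see [9] for early results. This choice already fails for Brownian motion on the circle, whose position is independent of its increments.

Earlier work obtains parts of (1). Ornstein and Shields [20] showed that diffusions such as reflected Brownian motion are Bernoulli flows, and Kosloff and Soo [14] constructed finitary isomorphisms between some of them. These isomorphisms commute with shifts but may use the future. Émery and Schachermayer [6] and Arnaudon [1] showed that the filtration of stationary Brownian motion on the circle, or on a compact manifold, is generated by a Brownian motion; see also [5]. Their codings are non-anticipative but do not commute with shifts. In discrete time, Rosenblatt [21] showed that the criterion conjectured by Wiener, a trivial remote past, is insufficient. Hoffman and Rudolph [8] and Jong [11] found a correct criterion when the innovations take finitely many values.

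Our main result (Theorem 2.1) is a necessary and sufficient condition for (1) with a finite-dimensional $W$. Besides the existence of a Brownian innovation, it requires that $X$ be generated after time $0$ by its past and a Brownian motion, and that two copies with independent pasts can be coupled, without anticipation, so as to stay close on average.

This result has three consequences. First, a causal factor of a white noise of any dimension can be coded as in (1) if it has a Brownian innovation (Theorem 3.1). This is a causal counterpart of Ornstein's factor theorem [19].

Second, every positive recurrent elliptic diffusion with locally Lipschitz coefficients satisfies (1), and two of them are causally isomorphic exactly when they have the same dimension (Theorem 4.2). To our knowledge, (1) was open even for Brownian motion on the circle.

Third, (1) holds for the randomly forced Navier–Stokes equation on the two-dimensional torus, at any viscosity, if enough modes are forced (Theorem 4.3).

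We use the Baire category method of Burton and Rothstein [3], as adapted to one-sided joinings in [8], so the codings are not explicit. The main step is a density theorem for rotations of the innovation among *stationary* bicausal couplings. On a finite horizon, related density results are due to Beiglböck, Pammer and Schrott [2] and to Cont and Lim [4].

**Outline.** Section 1 introduces filtered flows and their joinings. Section 2 proves the coding theorem. Section 3 treats causal factors. Section 4 applies the criterion to elliptic diffusions and to the Navier–Stokes equation.

## 1. Filtered flows, innovations and bicausal joinings

A *filtered flow* $\mathbf F=(\Omega,P,(\theta_t),(\mathcal F_t))$ consists of a standard probability space, a jointly measurable measure-preserving flow $(\theta_t)_{t\in\mathbb R}$, and increasing $\sigma$-fields $\mathcal F_t=\theta_t^{-1}\mathcal F_0$ that together generate all events. All $\sigma$-fields are completed. A continuous stationary process defines a filtered flow on its canonical space. An *observable* is a bounded $\mathcal F_0$-measurable random vector $R$, and we write $R_t=R\circ\theta_t$.

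An $\mathbf F$-Brownian motion $(B_t)_{t\in\mathbb R}$ is a Brownian motion with $B_0=0$ whose increment $B_t-B_s$, $s<t$, is $\mathcal F_t$-measurable and independent of $\mathcal F_s$. It is *equivariant* if $B_t\circ\theta_s=B_{t+s}-B_s$ a.s. for all $s,t$.

For $1\le n\le\infty$, the *white noise* $\mathbf W^n$ is the canonical space of a two-sided $n$-dimensional Brownian motion. Its flow is $\theta_tw=w(t+\cdot)-w(t)$, and its filtration $\mathcal W_t$ is generated by the increments before $t$.

A filtration $(\mathcal F_t)$ is *immersed* in a larger filtration $(\mathcal H_t)$ if $E[f|\mathcal H_t]=E[f|\mathcal F_t]$ for all $t$ and all bounded $\mathcal F_\infty$-measurable $f$.

**Definition 1.1.** A *causal factor map* is a measure-preserving map $\pi$ between filtered flows that commutes a.s. with each $\theta_t$ and pulls back the filtration of the target to a filtration immersed in that of the source. It is a *causal isomorphism* if these two filtrations coincide. We call $\mathbf F$ *white* if it is causally isomorphic to $\mathbf W^k$ for some finite $k$.

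Thus $\mathbf F$ is white when $\mathcal F_t$ is generated by the increments before $t$ of an equivariant Brownian motion $W$. For a stationary process this is property (1). By Itô's representation theorem, the following condition is necessary.

**Assumption 1 (Brownian innovation).** There is an equivariant $\mathbf F$-Brownian motion $\beta$, of finite dimension $k\ge1$, such that every $f\in L^2(P)$ can be written $f=E[f|\mathcal F_0]+\int_0^\infty h\cdot d\beta$ with $h$ predictable.

The integer $k$ is an invariant. Indeed, another innovation $\beta'=\int H\,d\beta$ has quadratic variation $\int HH^{\top}dt$. Hence $HH^\top=I_{k'}$, so $k'\le k$, and equality follows by symmetry.

A coupling $\lambda$ of two filtered flows $\mathbf F,\mathbf F'$ is *bicausal* if both filtrations are immersed in the joint filtration. We identify $\lambda$ with the Markov operator $K_\lambda f=E_\lambda[f|\omega']$ from $L^2(P)$ to $L^2(P')$. Bicausality then reads

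$$K_\lambda\,E[\,\cdot\,|\mathcal F_t]=E[\,\cdot\,|\mathcal F'_t]\,K_\lambda\qquad\text{for all }t.$$

Let $J(\mathbf F,\mathbf F')$ be the set of bicausal couplings invariant under $\theta_t\times\theta'_t$, which we call *joinings*. It is convex, compact and metrizable in the weak operator topology. Adjoints and compositions of joinings are joinings.

The operator $K_\lambda$ is an isometry exactly when $\omega$ is $\lambda$-a.s. a function of $\omega'$. If both $K_\lambda$ and $K_\lambda^*$ are isometries, then $\lambda$ is the graph of a causal isomorphism.

We will use the following fact about stable convergence. Suppose $\zeta^m$ is $\sigma(\beta)$-measurable and $(\beta,\zeta^m)$ converges in law to $(\beta,\zeta)$, with $\zeta$ independent of $\beta$. Then

$$E\,\Phi(\omega,\zeta^m)\longrightarrow E\int\Phi(\omega,z)\,P(\zeta\in dz)\tag{2}$$

for every bounded measurable $\Phi$ that is continuous in $z$. For $\Phi=f(\omega)g(z)$, this follows on replacing $f$ by $E[f|\beta]$, and $g$ may then also be the indicator of a continuity set. The extension to general $\Phi$ is the standard property of stable convergence [10].

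## 2. Causal isomorphism with white noise

### 2.1 The coding theorem

**Theorem 2.1 (Coding theorem).** *Let $\mathbf F$ satisfy Assumption 1. The following are equivalent.*

*(i) $\mathbf F$ is white.*

*(ii) The following two conditions hold.*

- *(a) There is a $k$-dimensional $(\mathcal F_t)$-Brownian motion $(B_t)_{t\ge0}$ such that $\mathcal F_t=\mathcal F_0\vee\sigma(B_s,\ s\le t)$ for $t\ge0$.*
- *(b) For every observable $R$ and $\varepsilon>0$, there are $T>1/\varepsilon$ and a bicausal coupling $(\omega,\omega')$ of $\mathbf F$ with itself, with independent pasts at time $0$, such that*
$$\frac1T\int_0^TE|R_t(\omega)-R_t(\omega')|\,dt<\varepsilon .$$

*(iii) For every observable $R$ and $\varepsilon>0$, there are $T>1/\varepsilon$, a predictable $O(k)$-valued process $h$ on $[0,T]$ and a bounded Borel map $Y$ such that the path $W'=\int_0^\cdot h\,d\beta$ on $[0,T]$ satisfies*

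$$\frac1T\int_0^TE|R_t-Y_t(W')|\,dt<\varepsilon .\tag{3}$$

*In this case causal isomorphisms form a dense $G_\delta$ subset of $J(\mathbf F,\mathbf W^k)$. Moreover, for any $\varepsilon>0$ the generating Brownian motion $W$ can be chosen with $E|W_t-\beta_t|^2\le\varepsilon|t|$ for all $t$.*

**Remark 1.** Condition (ii)(b) plays the role of the tree very weak Bernoulli property of [8]. For $k=1$, the last assertion says that $W$ is obtained by reversing the sign of $d\beta$ on a set of times of arbitrarily small density.

**Remark 2.** Assumption 1 and a trivial remote past do not suffice. Walsh's Brownian motion on a star with three edges, reflected at the tips, has both properties, but violates (ii)(a) by Tsirelson's theorem [22].

### 2.2 Density of rotations of the innovation

We begin on a finite horizon. The proof of the next lemma combines dynamic programming with the chattering argument of relaxed control.

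**Lemma 2.2 (Removal of external randomness).** *Let $\mathbf F$ satisfy Assumption 1 and be immersed in a filtration $(\mathcal H_t)_{t\ge0}$ on some probability space. Suppose that:*

- *$(W,\gamma)$ is an $(\mathcal H_t)$-Brownian motion on $[0,T]$, where $W$ has dimension $k$, $\gamma$ has finite dimension (possibly zero), and $[\gamma,\beta]=0$;*
- *$\xi$ is an $\mathcal H_0$-measurable real random variable independent of $\mathcal F_0$;*
- *$\Psi(\omega,w,y)$ is bounded, measurable, and uniformly Lipschitz in $w\in C([0,T],\mathbb R^k)$.*

*Then for each $\varepsilon>0$ there are a value $y$ and an $(\mathcal F_t)$-predictable $O(k)$-valued step process $h$ such that*

$$E\,\Psi\Big(\omega,\int_0^\cdot h\,d\beta,\,y\Big)\ge E\,\Psi\big(\omega,W,(\xi,\gamma)\big)-\varepsilon .$$

*In particular, if $\frac1T\int_0^TE|R_t-\tilde Y_t(W,\xi,\gamma)|\,dt<\varepsilon$ for some bounded Borel $\tilde Y$, then (3) holds for suitable $h$ and $Y$.*

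*Proof.* Write $d[W,\beta]=\rho\,dt$. The matrix $\rho$ is a contraction. For a contraction $a$, set $\sigma_a=(I-aa^\top)^{1/2}$. After adjoining an independent Brownian motion, we can write

$$dW=\rho\,d\beta+\sigma_\rho\,dV,$$

where $V$ is a Brownian motion orthogonal to $\beta$ and $\gamma$. Approximating $\rho$ in measure changes $W$ by a small amount in $L^2$ for the supremum norm. We may therefore assume that $\rho=\rho_j$ on $(t_j,t_{j+1}]$, where $0=t_0<\dots<t_n=T$, and that $\rho_j$ is $\mathcal H_{t_j}$-measurable with values in a finite set $A$ of contractions.

Let $\Delta_jw$ be the increment path of $w$ on $[t_j,t_{j+1}]$, and regard $\Psi$ as a function of these $n$ paths. Let $P_j(\omega,\cdot)$ be a regular conditional probability given $\mathcal F_{t_j}$, and let $\mathsf w$ denote Wiener measure. Put $\Psi_n=\Psi$ and, recursively,

$$\Psi_j^a(\omega,x,y)=\iint\Psi_{j+1}\big(\omega',(x,\ a\Delta_j\beta(\omega')+\sigma_av),y\big)\,P_j(\omega,d\omega')\,\mathsf w(dv),\qquad \Psi_j=\max_{a\in A}\Psi^a_j .$$

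Here $x$ consists of the first $j$ increment paths. For $j<n$ these functions are bounded, $\mathcal F_{t_j}$-measurable in $\omega$, and uniformly Lipschitz in $x$.

Given $\mathcal H_{t_j}$, the three objects $\omega$, $\Delta_jV$ and $(\gamma_t-\gamma_{t_j})_{t\ge t_j}$ are independent, with laws $P_j$, $\mathsf w$ and $\mathsf w$. To see this, let $f(\omega)$ be bounded. The $(\mathcal H_t)$-martingale $E[f|\mathcal F_t]$ is a stochastic integral with respect to $\beta$. Its product with any complex exponential martingale of $(V,\gamma)$ with deterministic integrand is therefore a martingale, which gives the claim.

It follows that

$$E\,\Psi_{j+1}(\omega,\Delta_{\le j}W,(\xi,\gamma))=E\,\Psi_j^{\rho_j}(\omega,\Delta_{<j}W,(\xi,\gamma))\le E\,\Psi_j(\omega,\Delta_{<j}W,(\xi,\gamma)).$$

Since $(\xi,\gamma)$ is independent of $\mathcal F_0$, some value $y$ satisfies $E\Psi_0(\omega,y)\ge E\Psi(\omega,W,(\xi,\gamma))$. Fix this $y$.

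Every contraction $a$ is a convex combination of orthogonal matrices. Choose deterministic $O(k)$-valued step functions $h^{a,m}$ on $(t_j,t_{j+1}]$ converging weakly to $a$. The Gaussian martingales $\int(h^{a,m}-a)\,d\beta$ are tight and asymptotically uncorrelated with $\beta$. Their covariances converge to that of $\sigma_a\Delta_jV$, so (2) applies to them.

Suppose $W'=\int h\,d\beta$ has been constructed on $[0,t_j]$. Choose an $\mathcal F_{t_j}$-measurable $a$ that maximizes $\Psi_j^a(\omega,\Delta_{<j}W',y)$, and put $h=h^{a,m}$ on $(t_j,t_{j+1}]$. By (2), for large $m$,

$$E\,\Psi_{j+1}(\omega,\Delta_{\le j}W',y)\ge E\,\Psi_j(\omega,\Delta_{<j}W',y)-\varepsilon/n .$$

Induction gives the first assertion.

For the second, approximate $\tilde Y$ in $L^1(dt\otimes\mathrm{Law}(W,\xi,\gamma))$ by a bounded map that is uniformly Lipschitz in $w$. Then take $\Psi=-\frac1T\int_0^T|R_t(\omega)-\tilde Y_t(w,y)|\,dt$. ∎

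For an $\mathcal F_0$-measurable $O(k)$-valued random variable $H$, the process $W^H_t=\int_0^tH\circ\theta_s\,d\beta_s$ is an equivariant $\mathbf F$-Brownian motion. The law $\lambda_H$ of $(\omega,W^H)$ belongs to $J(\mathbf F,\mathbf W^k)$, and $K^*_{\lambda_H}$ is an isometry.

**Proposition 2.3 (Stationary density).** *Under Assumption 1, the joinings $\lambda_H$ are dense in $J(\mathbf F,\mathbf W^k)$.*

We would like to repeat the construction of Lemma 2.2 periodically, but an equivariant map has no clock. We use the phase of a Fourier coefficient of the innovation as an approximate clock.

*Proof.* Let $\mathcal C$ be the closure of the set of $\lambda_H$. The topology is generated by test functions $\varphi(\omega,w)=\sum_{i\le p}f_i(\omega)g_i(w)$, where $f_i$ is bounded and $g_i$ is a bounded Lipschitz function of $w|_{[-L,L]}$ for some $L$.

*Step 1: periodic constructions belong to $\mathcal C$.* Fix $T>0$. Let $G:\mathbb C\times\Omega\to O(k)$ be measurable, with each $G(z,\cdot)$ being $\mathcal F_0$-measurable. Put

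$$z_s=e^{2\pi is/T}z,\qquad W^z_t=\int_0^tG(z_s,\theta_s\omega)\,d\beta_s,\qquad\lambda_G=\int\mathrm{Law}(\omega,W^z)\,\mathsf g(dz),$$

where $\mathsf g$ is the standard circular complex Gaussian law. We claim that $\lambda_G\in\mathcal C$.

The pair $(z_s,\theta_s\omega)$ has law $\mathsf g\otimes P$ for every $s$. By Itô's isometry, $\lambda_G$ is therefore continuous under convergence of $G$ in $\mathsf g\otimes P$-measure. So we may assume $G=\sum_i1_{D_i}(z)H_i(\omega)$, where $(D_i)$ is a finite partition whose boundaries are $\mathsf g$-null.

For integers $m\ge1$, define

$$Z^m_t=(mT)^{-1/2}\int_{t-mT}^te^{2\pi i(t-s)/T}\,d\beta^1_s,\qquad H^m=G(Z^m_0,\cdot).$$

Then $Z^m_t=Z_0^m\circ\theta_t$ is $\mathcal F_t$-measurable with law $\mathsf g$, and $H^m\circ\theta_s=G(Z^m_s,\theta_s\omega)$.

Fix a test function $\varphi$ and put $\zeta^m=e^{2\pi iL/T}Z^m_{-L}$. This variable is $\mathcal F_{-L}$-measurable, has law $\mathsf g$, and is asymptotically uncorrelated with every increment of $\beta$. Also

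$$E|Z_s^m-\zeta^m_s|^2\le\frac{4L}{mT}\qquad\text{for }|s|\le L.$$

Let $q:\mathbb C\to\mathbb C$ take finitely many values, on sets with null boundary, and satisfy $\mathsf g(|q(z)-z|>\delta)<\delta$. Uniformly in $|s|\le L$, the probability that $Z^m_s$ and $q(\zeta^m)_s$ lie in different cells $D_i$ is at most

$$\delta+\mathsf g\Big(\mathrm{dist}\big(z,\textstyle\bigcup_i\partial D_i\big)\le2\delta\Big)+o(1)\qquad(m\to\infty).$$

The same bound holds for $z_s$ and $q(z)_s$ under $\mathsf g$. By Itô's isometry and Doob's inequality, we may replace $W^{H^m}$ by $W^{q(\zeta^m)}$, and $W^z$ by $W^{q(z)}$, inside $\varphi$. The error vanishes as $m\to\infty$ and then $\delta\to0$. Finally, (2) gives

$$E\,\varphi(\omega,W^{q(\zeta^m)})=\sum_cE\big[\varphi(\omega,W^c)1_{\{q(\zeta^m)=c\}}\big]\longrightarrow\int E\,\varphi(\omega,W^{q(z)})\,\mathsf g(dz).$$

Hence $\lambda_{H^m}\to\lambda_G$.

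*Step 2: $\mathcal C$ is convex.* Take $G=H_1$ on a disc centred at $0$ and $G=H_2$ outside it. Step 1 shows that every convex combination of $\lambda_{H_1}$ and $\lambda_{H_2}$ belongs to $\mathcal C$.

*Step 3: no joining can be separated from $\mathcal C$.* Let $\lambda\in J(\mathbf F,\mathbf W^k)$, let $\varphi$ be a test function, and let $T>2L$. Apply Lemma 2.2 under $\lambda$ to

$$\Psi(\omega,w)=\frac1T\int_L^{T-L}\varphi(\theta_t\omega,\theta_tw)\,dt .$$

We obtain $W'=\int h\,d\beta$ with $E\Psi(\omega,W')\ge(1-2L/T)\lambda(\varphi)-\varepsilon$.

For $z=|z|e^{2\pi iu/T}$ with $0\le u<T$, set $G(z,\omega)=h_u(\theta_{-u}\omega)$. If $L<u<T-L$, then $W^z\circ\theta_u=\theta_uW'$ on $[-L,L]$, and so $E\varphi(\omega,W^z)=E\varphi(\theta_u\omega,\theta_uW')$. Since $u$ is uniform under $\mathsf g$,

$$\lambda_G(\varphi)\ge\lambda(\varphi)-\varepsilon-4L\|\varphi\|_\infty/T .$$

Letting $T\to\infty$ and $\varepsilon\to0$ gives $\sup_{\mu\in\mathcal C}\mu(\varphi)\ge\lambda(\varphi)$. By the Hahn–Banach theorem, $\lambda\in\mathcal C$. ∎

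### 2.3 From finite horizons to isomorphisms

For the opposite direction we need a clock that can be read from the noise. We use markers, in the spirit of Keane and Smorodinsky [12].

**Lemma 2.4 (Stationary approximate coding).** *Suppose condition (iii) of Theorem 2.1 holds. For any $f_1,\dots,f_p\in L^2(P)$ and $\delta>0$, there is $\mu\in J(\mathbf F,\mathbf W^k)$ such that $\|f_i-K_\mu f_i\|_{L^2(\mu)}<\delta$ for all $i$.*

*Proof.* By density and stationarity, we may assume that $R=(f_1,\dots,f_p)$ is an observable. Take $T,h,Y$ as in (3).

For a path $w$, let $\mathcal M(w)=\{t:|w^1_t-w^1_{t-1}|\ge1\}$. A *schedule* for $w$ is a set $\{\tau_i:i\in\mathbb Z\}$ satisfying

$$\tau_{i+1}=\min\big(\mathcal M(w)\cap[\tau_i+T+1,\infty)\big).\tag{4}$$

For almost every $w$, the closed set $\mathcal M(w)$ is unbounded in both directions and has gaps longer than $T+1$ arbitrarily far in the past.

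Let $(a,b)$ be such a gap. Every orbit of (4) started in $\mathcal M(w)$ before $b$ contains $b$, because its last point before $b$ is at most $a$. The forward orbits of the right endpoints of these gaps are therefore nested, and their union $S(w)$ is the unique schedule. It is equivariant, and $S(w)\cap(-\infty,t]$ is $\mathcal W_t$-measurable.

Let $\gamma$ be a $k$-dimensional white noise independent of $\omega$. Put $A_t=t-\max(S(\gamma)\cap(-\infty,t))$ and define

$$dW_t=1_{\{A_t\le T\}}\,h_{A_t}(\theta_{t-A_t}\omega)\,d\beta_t+1_{\{A_t>T\}}\,d\gamma_t .$$

This is an equivariant Brownian motion of the product flow, so the law $\mu$ of $(\omega,W)$ is a joining.

The point $\tau_{i+1}$ in (4) is determined by $\tau_i$ and the increments on $[\tau_i+T,\tau_{i+1}]$. There $W$ and $\gamma$ have the same increments. Thus $S(\gamma)$ is a schedule for $W$, and uniqueness gives $S(\gamma)=S(W)$. In particular,

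$$\hat Y=1_{\{A_0\le T\}}\,Y_{A_0}\big((\theta_{-A_0}W)|_{[0,T]}\big)$$

is a function of $W$ alone.

Condition on $\gamma$. On $\{A_0=u\}$ with $u\le T$, the path in this formula is $W'(\theta_{-u}\omega)$. Hence $E[\,|R-\hat Y|\,|\gamma]=E|R_u-Y_u(W')|$ on that event. The stationary point process $S(\gamma)$ has intensity at most $1/T$, so $A_0$ has a density bounded by $1/T$. Therefore

$$E|R-\hat Y|\le\varepsilon+\|R\|_\infty P(A_0>T).$$

If $A_0>T+1+\sqrt T$, then $\mathcal M(\gamma)$ does not meet $[-\sqrt T,0)$. Consequently

$$P(A_0>T)\le\frac{1+\sqrt T}{T}+P\big(\mathcal M(\gamma)\cap[-\sqrt T,0)=\emptyset\big),$$

which tends to $0$ as $T\to\infty$. Since $T>1/\varepsilon$, the quantity $E|R-E[R|W]|\le2E|R-\hat Y|$ is arbitrarily small. As $R$ is bounded, the same holds in $L^2$. ∎

**Proof of Theorem 2.1.**

(i)⇒(ii). We may take $\mathbf F=\mathbf W^k$, for which (a) is clear. Couple two white noises with independent increments before $0$ and equal increments after $0$. An observable is an $L^1$ limit of functions of the increments in a bounded window, so $E|R_t(\omega)-R_t(\omega')|\to0$. This gives (b).

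(ii)⇒(iii). In the coupling from (b), let $\xi$ generate the past of $\omega'$ at time $0$, and let $W=B(\omega')$. By (a), on $[0,T]$ the process $R_t(\omega')$ is a Borel function of $(t,W|_{[0,T]},\xi)$. Lemma 2.2 gives (3).

(iii)⇒(i). Write $J=J(\mathbf F,\mathbf W^k)$. For $f\in L^2(P)$ and $\varepsilon>0$, the set

$$\mathcal O(f,\varepsilon)=\{K\in J:\ \|f\|^2-\|Kf\|^2<\varepsilon^2\}$$

is open, by weak lower semicontinuity of the norm. We show that it is dense.

Let $K\in J$. Fix $f_1=f,f_2,\dots,f_p$ and $\delta<\varepsilon$, and take $\mu$ from Lemma 2.4. Then $\|K_\mu^*K_\mu f_i-f_i\|<\delta$ for all $i$.

Proposition 2.3, applied to $\mathbf W^k$, shows after taking adjoints that isometries are dense in $J(\mathbf W^k,\mathbf W^k)$. Choose isometries $V_n$ in this set converging weakly to $KK_\mu^*$. Then $V_nK_\mu\in J$ and

$$\|f\|^2-\|V_nK_\mu f\|^2=\|f\|^2-\|K_\mu f\|^2<\delta^2 .$$

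So $V_nK_\mu\in\mathcal O(f,\varepsilon)$. Moreover $V_nK_\mu f_i$ converges weakly to $KK_\mu^*K_\mu f_i$, which is within $\delta$ of $Kf_i$. This proves density.

The corresponding open sets defined with $K^*$ contain every $\lambda_H$, so they are dense by Proposition 2.3. Intersect both families over countable dense sets of functions and over $\varepsilon=1/n$. By Baire's theorem, the joinings for which $K$ and $K^*$ are both isometries form a dense $G_\delta$. These are the causal isomorphisms.

Finally, choose causal isomorphisms converging to $\lambda_I$, with generating Brownian motions $W^n$. Then $E[W_1^n\cdot\beta_1]\to k$, so $E|W_1^n-\beta_1|^2\to0$. Since $W^n-\beta$ has stationary orthogonal increments, $E|W^n_t-\beta_t|^2=|t|\,E|W^n_1-\beta_1|^2$. ∎

## 3. Causal factors of white noise

A stationary process may be given as a function of a noise with more components than its own innovation. The next result shows that the surplus can be removed and the coding made invertible.

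**Theorem 3.1 (Factor theorem).** *Let $\mathbf F$ satisfy Assumption 1. If $\mathbf F$ is a causal factor of $\mathbf W^n$ for some $n\le\infty$, then $\mathbf F$ is causally isomorphic to $\mathbf W^k$.*

*Proof.* We verify condition (iii) of Theorem 2.1. Let $B$ be the canonical process of $\mathbf W^n$ and $\omega=\pi(B)$. By immersion, $\beta$ is a $(\mathcal W_t)$-Brownian motion. Hence $d\beta=H(B)\,dB$ for $t\ge0$, where $H$ is a predictable $k\times n$ matrix with $HH^\top=I_k$. By equivariance, $H_{s+j}(B)=H_s(\theta_jB)$ almost everywhere, for integers $j\ge0$.

*Step 1: an invertible splitting of the noise.* Fix $R$ and $\varepsilon$. Choose a bounded $C$-Lipschitz function $r$ of finitely many coordinates of $B|_{[-\ell,0]}$ such that $E|R(\omega)-r(B)|<\varepsilon$. Choose $\delta>0$ with $4C\delta\sqrt{\ell+2}<\varepsilon$.

There are integers $N,L$ and a step process $H^0$ on $(0,1]$ with the following properties:

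- $H^0$ has orthonormal rows and vanishes beyond its first $N$ columns;
- on each step, $H^0$ is a function of the first $N$ coordinates of $B$, observed from time $-L$ to the left endpoint of the step;
- $E\int_0^1|H^0-H|^2dt<\delta^2$, in the Hilbert–Schmidt norm.

We take $N$ large enough to include the coordinates used by $r$. Extend $H^0$ by shifts to $(j,j+1]$ for integers $j\ge L$, and put $H^0=(I_k,0)$ on $(0,L]$.

Complete $H^0$ measurably to an $N\times N$ orthogonal step process $O$. Define the Brownian motion

$$(\beta^0,\gamma^0)=\int_0^\cdot O\,d(B^1,\dots,B^N),\qquad\text{so that }\beta^0=\int_0^\cdot H^0\,dB.$$

By induction over the steps, $(B^1,\dots,B^N)|_{[0,T]}$ is a Borel function of $(\beta^0,\gamma^0)|_{[0,T]}$, for any $T$.

*Step 2: a copy of $\mathbf F$ orthogonal to $\gamma^0$.* Let $B'$ be a copy of $B$, conditionally independent of $B$ given $\omega$, with $\pi(B')=\omega$. The operator of this coupling is $E[\,\cdot\,|\omega]$. By immersion it commutes with each $E[\,\cdot\,|\mathcal W_t]$. Thus $B$ and $B'$ are Brownian motions in their joint filtration $(\mathcal H_t)$.

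Put $H'=H(B')$ and $U'=B'-\int_0^\cdot H'^\top d\beta$. Then $[U',\beta]=0$ and $d[U']=(I-H'^\top H')\,dt$.

Let $0\le s<t$, and let $a,a'$ be bounded functions of the pasts of $B,B'$ at time $s$. Assumption 1 and $[U',\beta]=0$ give $E[a'(U'_t-U'_s)|\omega]=0$. By conditional independence,

$$E\big[aa'(B^i_t-B^i_s)(U'^j_t-U'^j_s)\big]=0\qquad\text{for all }i,j.$$

Hence $[U',B]=0$.

Now let $B''=B'$ at negative times, and for $t\ge 0$ let

$$B''_t=U'_t+\int_0^tH'^\top d\beta^0 .$$

By Lévy's characterization, $B''$ is an $(\mathcal H_t)$-Brownian motion, and $[B'',\gamma^0]=0$. So $\omega''=\pi(B'')$ is a copy of $\mathbf F$ immersed in $(\mathcal H_t)$. Its innovation $\int H(B'')\,dB''$ is orthogonal to $\gamma^0$.

*Step 3: the new copy is still approximately coded by $B$.* We have $B''-B'=\int H'^\top(H^0-H)\,dB$. On each $(j,j+1]$ with $j\ge L$, the expected total quadratic variation of this martingale is less than $\delta^2$. For $t\ge L+\ell$, Doob's inequality gives

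$$E|r(\theta_tB'')-r(\theta_tB')|\le4C\delta\sqrt{\ell+2}<\varepsilon .$$

Compare successively $R_t(\omega'')$, $r(\theta_tB'')$, $r(\theta_tB')$, $R_t(\omega)$ and $r(\theta_tB)$. This yields

$$E|R_t(\omega'')-r(\theta_tB)|<4\varepsilon\qquad\text{for }t\ge L+\ell .$$

Set $\tilde Y_t=r(\theta_tB)1_{\{t\ge L+\ell\}}$. By Step 1, on $[0,T]$ this is a Borel function of $(t,\beta^0,\gamma^0)$. For large $T$ we have $\frac1T\int_0^TE|R_t(\omega'')-\tilde Y_t|\,dt<5\varepsilon$. Lemma 2.2, applied to $\omega''$ with $(W,\gamma)=(\beta^0,\gamma^0)$, gives (3) with $5\varepsilon$ in place of $\varepsilon$. ∎

## 4. Coding of diffusions and of randomly forced fluids

Let $X$ be a stationary continuous Markov process in a Polish metric space. A coupling $(X_t,X'_t)_{t\ge0}$ is *co-adapted* if each coordinate is Markov, with the given transition function, in the joint filtration.

**Proposition 4.1.** *Suppose the flow of $X$ satisfies Assumption 1 and condition (ii)(a). Suppose also that two copies with independent stationary initial values admit a co-adapted coupling with $\mathrm{dist}(X_t,X_t')\to0$ a.s. Then the flow is white.*

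*Proof.* Attach independent stationary pasts to the initial values. By the Markov property the resulting coupling is bicausal. If $R$ is a bounded Lipschitz function of finitely many past values, then $E|R_t(X)-R_t(X')|\to0$. Such functions are $L^1$-dense among observables and both marginals are stationary, so (ii)(b) holds. ∎

### 4.1 Elliptic diffusions

**Assumption 2 (Positive recurrent elliptic diffusion).** $M$ is a connected smooth $d$-dimensional manifold without boundary. In each chart the generator is $\frac12a^{ij}\partial_i\partial_j+b^i\partial_i$, with $a,b$ locally Lipschitz and $a$ positive definite. The diffusion does not explode and has an invariant probability measure.

**Theorem 4.2 (Classification of elliptic diffusions).** *Under Assumption 2, the stationary diffusion is causally isomorphic to $\mathbf W^d$. Two such diffusions are causally isomorphic if and only if they have the same dimension.*

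*Proof.* Choose a locally finite cover by relatively compact open sets $U_\alpha$ whose closures lie in charts. Choose a Borel partition $(M_\alpha)$ with $\overline{M_\alpha}\subset U_\alpha$. Let $\sigma_\alpha=a^{1/2}$ in chart $\alpha$, and define

$$d\beta=\sigma_\alpha(X)^{-1}\big(dX-b(X)\,dt\big)\qquad\text{on }\{X\in M_\alpha\},$$

computed in that chart. This is an equivariant $d$-dimensional Brownian motion.

For $t\ge0$, define $B$ by the same formula, but keep chart $\alpha$ until $X$ leaves $U_\alpha$. At that time, switch to the chart of the partition cell containing $X$. By continuity of paths, the switching times tend to infinity. Strong well-posedness in each chart gives $\mathcal F_t=\mathcal F_0\vee\sigma(B_s,\ s\le t)$, which is (ii)(a). The Brownian motions $B$ and $\beta$ differ by a predictable orthogonal matrix, so Assumption 1 holds as well.

We now use the reflection coupling of Lindvall and Rogers [16]. Take a chart with $a(0)=I$ and work in the ball of radius $r$ about $0$. Put $D=X-X'$ and $e=D/|D|$. Drive $X$ by a Brownian motion $\tilde B$ and $X'$ by $\int(I-2ee^\top)\,d\tilde B$, until the time $\vartheta$ at which they meet or one of them leaves the ball. Then

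$$dD=(2ee^\top+O(r))\,d\tilde B+O(r)\,dt .$$

By Itô's formula, the drift of $|D|^{1/2}$ is $|D|^{-3/2}(-\frac12+O(r))$, which is at most $-1$ for small $r$. Hence $E\vartheta\le|D_0|^{1/2}$. Each coordinate, started near $0$, is unlikely to leave the ball in a short time. So there is a smaller ball $U$ such that, starting from $U\times U$, the two copies meet before leaving with probability at least $1/2$.

Two independent copies form a nondegenerate diffusion on the connected manifold $M\times M$ with an invariant probability measure. Such a diffusion hits every nonempty open set almost surely, from every starting point [13]. Run the copies independently until they enter $U\times U$, attempt the reflection coupling, and repeat after each failure. They meet almost surely, and we then move them together.

Proposition 4.1 gives the first assertion. The second follows from the invariance of the dimension of the innovation. ∎

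**Remark 3.** Brownian motion on a compact connected $d$-manifold is thus causally isomorphic to the $d$-dimensional Ornstein–Uhlenbeck process. Reflected Brownian motion on an interval of any length is a causal factor of Brownian motion on a circle and satisfies Assumption 1. It is therefore white by Theorem 3.1.

### 4.2 The two-dimensional Navier–Stokes equation

Let $\mathsf H$ be the space of mean-zero divergence-free $L^2$ vector fields on $\mathbb T^2$, with norm $|\cdot|$. Let $\mathsf A$ be the Stokes operator, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$, and put $\|u\|=|\mathsf A^{1/2}u|$. Let $\Pi$ be the projection onto the first $k$ eigenfunctions. Consider

$$du+\big(\nu\mathsf Au+\mathsf B(u,u)\big)\,dt=Q\,d\beta,\tag{5}$$

where $\nu>0$, $\mathsf B$ is the Navier–Stokes bilinear term, and $Q:\mathbb R^k\to\Pi\mathsf H$ is a linear bijection. Put $\mathcal E=\operatorname{tr}QQ^*$.

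We use the following standard facts [15].

- Equation (5) is strongly well posed in $\mathsf H$ and has a stationary solution.
- $(\mathsf B(u,v),v)=0$ and $|(\mathsf B(v,u),v)|\le c_0\|u\|\,|v|\,\|v\|$ for a constant $c_0$.
- For every $\eta>0$, two independent solutions with arbitrary initial data almost surely enter the ball $\{|u|\le\eta\}$ simultaneously.

**Theorem 4.3 (Coding of the Navier–Stokes flow).** *If $\lambda_{k+1}>c_0^2\mathcal E/\nu^3$, then any stationary solution of (5) is causally isomorphic to $\mathbf W^k$.*

The usual ergodicity proofs add a feedback drift to the noise of the second solution; see [7]. Here that noise must remain Brownian. We therefore store the feedback in an auxiliary variable, which we control by stabilization by multiplicative noise [13].

*Proof.* The equation expresses $\beta$ as an equivariant adapted function of $u$. Together with strong well-posedness, this gives Assumption 1 and (ii)(a).

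Let $\kappa=\nu\lambda_{k+1}/2$, let $\Lambda$ be a large constant, and let $\gamma$ be an independent scalar Brownian motion. Let $u'$ solve (5) driven by $\beta'$, where

$$v=u-u'-Q\zeta,\qquad d\zeta=\kappa Q^{-1}\Pi v\,dt+d\beta-d\beta',\qquad\zeta_0=0,$$

$$d\beta'=(I-ss^\top)^{1/2}d\beta+s\,d\gamma,\qquad s=\Lambda\zeta .$$

Put $V=|v|+\alpha|\zeta|$, where $\alpha>0$ is small. Stop the system at the time $\vartheta$ when $V$ reaches a level $r$, chosen so that $V\le r$ implies $|s|\le\frac12$ and $|u-u'|\le1$. Up to $\vartheta$, the added coefficients are Lipschitz, the system is well posed, and $\beta'$ is a Brownian motion.

Below, $C$ depends only on $\nu,k,Q$. With $w=u-u'=v+Q\zeta$,

$$\frac{dv}{dt}=-\nu\mathsf Aw-\mathsf B(u,w)-\mathsf B(w,u)+\mathsf B(w,w)-\kappa\Pi v .$$

Take the scalar product with $v$. Use the smoothness of $Q\zeta$, the properties of $\mathsf B$, and the inequality $\frac\nu2\|v\|^2+\kappa|\Pi v|^2\ge\kappa|v|^2$. We obtain

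$$\frac{d|v|}{dt}\le(\Gamma-\kappa)|v|+C(1+\|u\|)|\zeta|,\qquad\Gamma=\frac{c_0^2\|u\|^2}{2\nu}.$$

Next, $d\beta-d\beta'=s\,dN$, where

$$dN=\frac{s\cdot d\beta}{1+\sqrt{1-|s|^2}}-d\gamma,\qquad1\le\frac{d[N]}{dt}\le2 .$$

Variation of constants in the equation for $\zeta$ gives $d|\zeta|\le C|v|\,dt+\Lambda|\zeta|\,dN$.

If $V$ reaches $0$, it stays there. Before that time, put $y=\alpha|\zeta|/V\in[0,1]$ and $m=\kappa+C(1+\|u\|)/\alpha$. Itô's formula gives

$$d\log V\le\Big(\Gamma-\kappa+\alpha C+my-\frac{\Lambda^2y^2}2\Big)dt+\Lambda y\,dN\le\Big(\Gamma-\kappa+\alpha C+\frac{m^2}{2\Lambda^2}\Big)dt+\Lambda y\,dN .$$

The energy identity and the exponential martingale inequality yield

$$\nu\int_0^t\|u\|^2\le|u_0|^2+\mathcal Et+\Xi\qquad\text{for all }t\ge0,$$

where $\Xi\ge0$ has an exponential tail, uniformly in $u_0$. The hypothesis of the theorem says that $\kappa>c_0^2\mathcal E/(2\nu^2)$. We can therefore choose first $\alpha$ and then $\Lambda$ so that, for some $\delta>0$ and $C'<\infty$,

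$$\log V_t\le\log V_0-2\delta t+C'(|u_0|^2+\Xi)+\int_0^t\Lambda y\,dN\qquad\text{for }t\le\vartheta.$$

The last martingale has quadratic variation at most $2\Lambda^2t$. It is thus bounded by $\delta t+\Xi'$, where $\Xi'$ also has a uniform exponential tail.

Consequently $V_t\to0$ a.s. on $\{\vartheta=\infty\}$. Moreover, $P(\vartheta=\infty)\ge\frac12$ whenever $|u_0|,|u_0'|\le\eta$, for a sufficiently small $\eta$.

Run two copies independently until both lie in the ball of radius $\eta$, then apply this coupling, and start again after each failure. Almost surely one attempt never stops, and then $|u_t-u'_t|\to0$. Proposition 4.1 completes the proof. ∎
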